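\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\ph}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Wu}{W^{\mathrm u}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

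\begin{document}

\title[Exact growth of curves on surfaces]{Exact growth of curves and equilibrium measures for smooth surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a $C^\infty$ diffeomorphism $f$ of a closed surface with topological entropy $h>0$, we determine the subexponential factor in Yomdin's bound on the growth of curves. If $f$ is topologically mixing, then for every smooth curve $\gamma$ the length of $f^n\gamma$ is $c(\gamma)e^{nh}$ up to an exponentially smaller error. Without mixing the factor is at most polynomial. We deduce uniform counting bounds and construct finite leaf measures whose images converge exponentially fast to the equilibrium measure. The proofs apply to H\"older potentials with a pressure gap. They rest on a quasi-compactness theorem for a transfer operator that requires no hyperbolicity assumption on $f$.
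\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}

For a mixing Anosov diffeomorphism with entropy $h$, the volume of the $n$th image of an unstable disc is asymptotic to a constant times $e^{nh}$. That constant, as a function of the disc, is the leaf measure of Margulis \cite{Ma70,RS75}, from which one builds the measure of maximal entropy. Climenhaga, Pesin, and Zelerowicz \cite{CPZ} obtained such leaf measures from Bowen's analogue of Hausdorff measure \cite{Bo73}.

With a view toward non-uniform hyperbolicity, Climenhaga and Day \cite{CD23} carried this construction to general shift spaces. They showed that the leaf measures are finite under a \emph{uniform counting bound}, which says that the partition sums exceed $e^{nP}$ by at most a constant factor, where $P$ is the pressure. Bounds of this kind are also central to the work on dispersing billiards in \cite{BD20,CD26}. In all of these settings the bound comes from uniform hyperbolicity or from some form of specification.

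A general diffeomorphism has neither. Write $|\gamma|$ for the length of a curve $\gamma\colon[0,1]\to M$, and $f^n\gamma$ for $f^n\circ\gamma$. If $f$ is a $C^\infty$ diffeomorphism of a closed surface with entropy $h$, then the theorems of Yomdin \cite{Yo87} and Newhouse \cite{Ne88} give
\begin{equation}\label{eqn:YN}
\sup_{\gamma\in C^\infty}\ \varlimsup_{n\to\infty}\frac1n\log|f^n\gamma|=h.
\end{equation}
This leaves an undetermined factor $e^{o(n)}$, which accounts for the folding of curves near tangencies. We determine this factor whenever $h>0$.

\begin{thma}\label{thm:A}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface $M$ with topological entropy $h>0$. There is $\delta>0$ such that the following hold for every $C^\infty$ curve $\gamma\colon[0,1]\to M$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item If $f$ is topologically mixing, there is $c(\gamma)\geq0$ such that
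\[
|f^n\gamma|=c(\gamma)e^{nh}+O(e^{n(h-\delta)}).
\]
\item If $f$ is topologically transitive, the same holds with $c(\gamma)$ replaced by a periodic function of $n$.
\item In general, the same holds with $c(\gamma)$ replaced by $\sum_\omega\omega^np_{\omega,\gamma}(n)$. Here $\omega$ ranges over a finite subset of the unit circle, and the $p_{\omega,\gamma}$ are polynomials of degree at most $J$. The set and $J$ depend only on $f$. In particular $|f^n\gamma|=O(n^Je^{nh})$.
\end{enumerate}
In \textup{(1)} and \textup{(2)}, the leading coefficient is positive for every unstable arc around almost every point of the measure of maximal entropy. For some finite $r$, the implied constants are uniform over $C^r$-bounded sets of curves.
\end{thma}

In particular, we obtain the uniform counting bound for separated sets, and a sharp form of Kozlovski's integral formula for entropy \cite{Ko98}.

\begin{cora}\label{cor:B}
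Let $f$ be as in Theorem \ref{thm:A}.
\begin{enumerate}[label=\upshape(\arabic*)]
\item If $f$ is topologically transitive, then for each $\eps>0$ there is $C_\eps$ such that every $(n,\eps)$-separated subset of $M$ has at most $C_\eps e^{nh}$ points.
\item If $f$ is topologically mixing, then $\int_M\|Df^n_x\|\,dx=ce^{nh}+O(e^{n(h-\delta)})$ for some $c,\delta>0$.
\end{enumerate}
\end{cora}

\begin{remark}\label{rmk:known}
Asymptotics of this kind are classical in the uniformly hyperbolic case, and there are holomorphic analogues such as \cite{BS91}. For general smooth surface diffeomorphisms, the results on lengths of curves known to us concern only the exponential rate; see \cite{Za26} for recent work in finite smoothness.

Much more is known about invariant measures. Buzzi, Crovisier, and Sarig proved that there are finitely many ergodic measures of maximal entropy \cite{BCS22a}, and later established strong positive recurrence and exponential mixing \cite{BCS25}. See Luo and Yang \cite{LY26} for potentials, and Liao and Tong \cite{LT26} for periodic orbits. The symbolic codings behind this theory describe orbits that return to Pesin blocks. The length of $f^n\gamma$ involves every orbit segment that starts on $\gamma$, whether or not it is coded. We use this theory only through the qualitative statement \ref{F:unique} below, and Theorem \ref{thm:A}(3) does not use it at all.
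\end{remark}

\begin{remark}
The polynomial factor in (3) does occur: consider an Axiom A diffeomorphism with two horseshoes of entropy $h$ joined by a transverse heteroclinic orbit. We do not prove that the numbers $\omega$ in (3) are roots of unity.
\end{remark}

Theorem \ref{thm:A} and Corollary \ref{cor:B} are deduced in \S\ref{sec:applications} from the first of the following general results.
\begin{itemize}
\item \S\ref{sec:growth}, Theorem \ref{thm:growth}: Asymptotics for lengths weighted by a potential.
\item \S\ref{sec:leaf}, Theorem \ref{thm:leaf}: Leaf measures on arbitrary curves, their equidistribution, and their description via dimension theory.
\item \S\ref{sec:operator}, Theorem \ref{thm:spectral}: Quasi-compactness of the transfer operator.
\end{itemize}

\subsection{Description of setting}\label{sec:setting}

Throughout, $f$ is a $C^\infty$ diffeomorphism of a closed Riemannian surface $M$, and $\ph\colon M\to\RR$ is $\alpha$-H\"older for some $\alpha\in(0,1]$. Write $S_n\ph=\sum_{k<n}\ph\circ f^k$. The pressure is $P=P(\ph)=\sup_\nu(h(f,\nu)+\int\ph\,d\nu)$, where $\nu$ ranges over invariant probability measures, and a maximizer is an \emph{equilibrium measure}. We always assume the pressure gap
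\begin{equation}\label{eqn:gap}
P(\ph)>\sup_\nu\int\ph\,d\nu .
\end{equation}
For $\ph=0$ this says that $h>0$. It forces every equilibrium measure to have positive entropy. We use the following facts.

\begin{enumerate}[label=\upshape(F\arabic*)]
\item\label{F:usc} Entropy is upper semi-continuous \cite{Ne89}. Hence equilibrium measures exist, and if $\mu$ is the only one, then $P(\ph+sq)=P(\ph)+s\int q\,d\mu+o(s)$ for continuous $q$.
\item\label{F:ruelle} The Lyapunov exponents of an ergodic $\nu$ with positive entropy satisfy $\chi^-\leq-h(f,\nu)$ and $\chi^+\geq h(f,\nu)$ \cite{Ru78}.
\item\label{F:katok} For such $\nu$ and every $\eps>0$, there is a horseshoe on which $\ph$ has pressure at least $h(f,\nu)+\int\ph\,d\nu-\eps$ \cite{Ka80,Ge16}.
\item\label{F:pesin} For such $\nu$, almost every $x$ has an unstable manifold $\Wu(x)$. This is an injectively immersed smooth curve that depends measurably and equivariantly on $x$, and the length of each of its compact arcs tends to $0$ under $f^{-n}$. For each $\eps>0$ there is a measurable $b(x)>0$ such that the points $y$ with $d(f^{-n}x,f^{-n}y)\leq b(x)e^{-\eps n}$ for all $n\geq0$ lie in a single compact arc of $\Wu(x)$ \cite{Ru79}.
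\item\label{F:unique} An ergodic equilibrium measure with positive entropy is isomorphic to the product of a Bernoulli scheme and a finite rotation \cite{Sa11}. If $f$ is topologically transitive there is at most one such measure, and if $f$ is topologically mixing it is Bernoulli \cite[\S1.3]{BCS22a}.
\end{enumerate}

\subsection{Growth of weighted length}\label{sec:growth}

Given a smooth curve $\gamma\colon[0,1]\to M$, which need not be immersed, define a measure on $[0,1]$ and its total weight by
\[
d\lambda_n^\gamma(t)=e^{S_n\ph(\gamma(t))}\,|(f^n\gamma)'(t)|\,dt,
\qquad
\Lambda_n(\gamma)=\lambda_n^\gamma([0,1]).
\]

\begin{theorem}\label{thm:growth}
There are $\delta>0$, integers $r$ and $J$, and finitely many numbers $\omega$ of modulus $1$, such that for every smooth curve $\gamma$,
\begin{equation}\label{eqn:expansion}
e^{-nP}\Lambda_n(\gamma)=\sum_\omega\omega^np_{\omega,\gamma}(n)+O(e^{-\delta n})
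\end{equation}
for some polynomials $p_{\omega,\gamma}$ of degree at most $J$. The coefficients and the implied constant are bounded on $C^r$-bounded sets of curves.

If there is a unique equilibrium measure $\mu$, then $J=0$ and each $\omega$ is a root of unity. In this case, for $\mu$-a.e.\ $x$, the sum in \eqref{eqn:expansion} is positive for all $n$ whenever $\gamma$ parametrizes a neighborhood of $x$ in $\Wu(x)$. If $\mu$ is also mixing, then only $\omega=1$ occurs.
\end{theorem}

\subsection{Construction of the leaf measures}\label{sec:leaf}

In a shift space the dimension theoretic construction uses covers by cylinders. Here we use arcs on which $f^n\gamma$ has bounded geometry. Fix a large integer $r$. Call $(I,n)$ a \emph{chart} for $\gamma$ if $I\subset[0,1]$ is a closed interval and $|I|^s\max_I|(f^n\gamma)^{(s)}|\leq1$ for $1\leq s\leq r$, with derivatives taken in a fixed isometric embedding of $M$ in Euclidean space. Put
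\[
\HHH_\gamma(E)=\lim_{N\to\infty}\inf\sum_i\exp\Big(\max_{I_i}S_{n_i}\ph\circ\gamma-n_iP\Big).
\]
The infimum is over countable families of charts $(I_i,n_i)$ that cover $E$ and have $n_i\geq N$ and $|I_i|\leq1/N$.

\begin{theorem}\label{thm:leaf}
Suppose that the equilibrium measure $\mu$ is unique and mixing, as is the case when $f$ is topologically mixing. Then the following hold for every smooth curve $\gamma$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item The measures $e^{-nP}\lambda_n^\gamma$ converge weakly to a finite non-atomic measure $m_\gamma$.
\item There is a probability measure $\nu^{\mathrm u}$ on $M$, independent of $\gamma$, such that for every H\"older $q\colon M\to\RR$,
\begin{align*}
e^{-nP}\int q(f^n\gamma(t))\,d\lambda_n^\gamma(t)&=\|m_\gamma\|\int q\,d\nu^{\mathrm u}+O(e^{-\delta n}),\\
\int q(f^n\gamma(t))\,dm_\gamma(t)&=\|m_\gamma\|\int q\,d\mu+O(e^{-\delta n}),
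\end{align*}
where $\delta>0$ may depend on the H\"older exponent of $q$.
\item For each sufficiently large $r$ there is $C$, independent of $\gamma$, such that $C^{-1}m_\gamma\leq\HHH_\gamma\leq Cm_\gamma$ on Borel sets.
\end{enumerate}
\end{theorem}

\subsection{The transfer operator}\label{sec:operator}

Let $\BBB_0$ be the space of functions $G\colon TM\to\mathbb C$ that satisfy $G(cv)=|c|G(v)$ for $c\in\RR$ and are $\alpha$-H\"older on the unit tangent bundle. The basic example is the length element $\one(v)=|v|$. Such functions can be integrated along curves against a test function $\psi$, and $f$ acts on them by weighted pullback:
\[
G_\gamma(\psi)=\int\psi(t)\,G(\gamma'(t))\,dt,
\qquad
(\LLL G)(v)=e^{\ph(x)}G(Df_xv)\quad(v\in T_xM).
\]
Thus $(\LLL^n\one)_\gamma=\lambda_n^\gamma$.

\begin{theorem}\label{thm:spectral}
The operator $\LLL$ extends to the completion $\BBB$ of $\BBB_0$ in the norm \eqref{eqn:norms} below. Its spectral radius on $\BBB$ is $e^P$, and its essential spectral radius is strictly smaller.
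\end{theorem}

The norm is modeled on those of Gou\"ezel--Liverani \cite{GL08} and Demers--Liverani \cite{DL08}. Since there is no invariant cone field, we test against all curves that are bounded in $C^r$, including singular and constant ones. The image of such a curve is cut into curves of the same kind by Yomdin's method \cite{Yo87}, and the pieces form a tree, as in Burguet's work \cite{Bu24}.

The main estimate, Proposition \ref{prop:key}, says that the direction normal to the curve is contracted on average over this tree. We use a small H\"older exponent to exploit contraction on average, following Le Page \cite{LP82}. The principle that a curve loses entropy when its tangent is not expanded comes from \cite{BCS22b,Bu24}. We obtain it here from a dichotomy for stationary measures on branches of the tree. Either the curve is singular at the marked point, and there is almost no branching, or its tangent there is the unstable direction, and Ruelle's inequality applies.

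\section{Applications}\label{sec:applications}

Theorem \ref{thm:A} is the case $\ph=0$ of Theorem \ref{thm:growth}, by \ref{F:usc} and \ref{F:unique}. We now prove Corollary \ref{cor:B}.

\subsection{Separated sets}

We may assume that $\eps$ is less than the injectivity radius. Let $E$ be $(n,\eps)$-separated, and cover $M$ by finitely many open discs $B(p_i,\eps/8)$. For each $i$ and each $0\leq k<n$, let $O_{k,i}$ be the circle around $p_i$ whose radius is chosen uniformly at random from $[\eps/8,\eps/4]$, all choices being independent.

Almost surely, $E$ misses the simple closed curves $f^{-k}O_{k,i}$. Two points in the same component of the complement of these curves stay within $\eps/2$ of each other up to time $n-1$, so each component contains at most one point of $E$. Add the curves one at a time. A curve that meets the previous ones in $j$ points creates at most $j+1$ new components. Hence $\#E$ is at most $O(n)$ plus the total number of pairwise intersection points.

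The distance to $p_i$ is $1$-Lipschitz, so a fixed curve $\gamma$ meets $O_{k,i}$ in at most $8|\gamma|/\eps$ points on average. For $k'\leq k$ and $(k',i')\neq(k,i)$, Theorem \ref{thm:A}(2) therefore bounds the expected size of $f^{k-k'}O_{k',i'}\cap O_{k,i}$ by $Ce^{(k-k')h}$. Summing over all pairs gives $\#E\leq C_\eps e^{nh}$.

\subsection{The integral of the derivative}

Let $s_1\geq s_2$ be the singular values of $Df^n_x$. The mean of $|Df^n_xv|$ over unit vectors $v$ is $\frac2\pi s_1+O(s_2)$, and $\int s_2\,dx\leq\int|\det Df^n|^{1/2}\,dx=O(1)$. Let $\gamma_v$ be the geodesic arc of length $1$ with initial velocity $v$. Liouville measure is invariant under the geodesic flow, so $|Df^nv|$ and $|f^n\gamma_v|$ have the same integral over the unit tangent bundle. Theorem \ref{thm:A}(1) now gives the expansion. The constant $c$ is positive because $\int\|Df^n_x\|\,dx$ has exponential growth rate $h$ \cite{Ko98}. \qed

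\section{Trees of curves}\label{sec:trees}

Regard $M$ as a Riemannian submanifold of $\RR^d$. Extend each iterate of $f$ to a neighborhood of $M$ by precomposing with the nearest point projection; this does not change the norm of the derivative at points of $M$. Let $R=\log\max(\|Df\|_\infty,\|Df^{-1}\|_\infty)$, which is positive. We write composition by juxtaposition.

\subsection{One subdivision}

Given integers $r\geq3$ and $L\geq1$ and a number $0<\rho\leq2^{-r}$, put $g=f^L$ and $A=e^{LR}$. Let $\CCC$ be the set of maps $\sigma\colon[-3,3]\to M$ with Lipschitz $(r-1)$st derivative and
\[
\|\sigma\|_r:=\max_{1\leq s\leq r}\|\sigma^{(s)}\|_\infty\leq\rho .
\]
This set is compact in the uniform metric, and uniform convergence in $\CCC$ implies $C^{r-1}$ convergence. We call $[-1,1]$ the \emph{core}. A family of intervals \emph{tiles} the core if it covers it exactly and has disjoint interiors.

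\begin{lemma}\label{lem:subdivide}
There is $C_r$, depending only on $r$ and $d$, such that the following holds with $B=C_rA^{1/r}$ when $\rho$ is small enough. There is a finite set $\Theta$ of increasing affine maps such that each $\sigma\in\CCC$ admits $S\subset\Theta$ with these properties.
\begin{enumerate}[label=\upshape(\alph*)]
\item The intervals $\theta([-1,1])$, $\theta\in S$, tile the core, and $\theta'\leq\frac16A^{-1/r}$.
\item $\|g\sigma\theta\|_r\leq\rho/2$ for all $\theta\in S$.
\item Each open ball of radius $d\rho$ contains $g\sigma\theta(0)$ for at most $B$ maps $\theta\in S$.
\item For at most $B$ maps $\theta\in S$ does $\theta([-3,3])$ contain a point where $|(g\sigma)'|<\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\rho$ the chain rule gives $\|g\sigma\|_r\leq2A\rho$. Tile the core by $\lceil6A^{1/r}\rceil$ equal intervals $\kappa([-1,1])$, with $\kappa$ affine, and fix one such $\kappa$. Then $|(g\sigma\kappa)^{(r)}|\leq\rho/108$. If $Q$ is the Taylor polynomial of $g\sigma\kappa$ at $0$ of degree $r-1$, then $g\sigma\kappa-Q$ and its first $r$ derivatives are bounded by $\rho/4$ on $[-3,3]$.

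For a dyadic subinterval $I$ of the core, let $\theta_I$ be the increasing affine map from the core onto $I$. Take the maximal $I$ with $\|Q\theta_I\|_r\leq\rho/4$, and put the corresponding maps $\kappa\theta_I$ in $S$. These $I$ tile the core. They have bounded depth because $\|Q\|_r\leq3A\rho$, so $\Theta$ is finite. This gives (a) and (b).

If a selected $I$ is not the whole core, then its dyadic parent $I^*$ has $\|Q\theta_{I^*}\|_r>\rho/4$. All norms on polynomials of degree less than $r$, modulo constants, are equivalent. Hence $Q|_I$ has length at least $c\rho$, where $c=c(r,d)>0$. Each coordinate of $Q$ has at most $r$ intervals of monotonicity, so the part of $Q$ inside a ball of radius $K\rho$ has length at most $2drK\rho$. Thus only $O_{r,d,K}(1)$ of the points $g\sigma\kappa\theta_I(0)$ lie in any ball of radius $K\rho$. Summing over $\kappa$ gives (c).

If $|(g\sigma)'(\kappa t)|<\rho$, then $|Q'(t)|\leq\rho$. The set of $t\in[-3,3]$ with $|Q'(t)|\leq\rho$ has at most $r$ components, and the image of each under $Q$ has diameter at most $6\rho$. So for each $\kappa$, the points $g\sigma\kappa\theta_I(0)$ relevant to (d) lie in $r$ balls of radius $7\rho$, and the same count applies.
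\end{proof}

The set of pairs $(\sigma,S)$ satisfying (a)--(d) is compact, because the inequalities in (c) and (d) that are being counted are strict.

We now fix the parameters. Let $2\Gamma=P(\ph)-\sup_\nu\int\ph\,d\nu$ and
\[
\beta=\min\Big(\frac\alpha3,\frac\Gamma{4R}\Big).
\]
Take any $r\geq\max(3,8R/\beta\Gamma)$. Then take $L$ so large that
\begin{equation}\label{eqn:eta}
\eta:=\frac1L\log\big(7^d(B+2)\big)\leq\frac{2R}r\leq\frac{\beta\Gamma}4,
\end{equation}
and take $\rho$ as in Lemma \ref{lem:subdivide}. Until the end of \S\ref{sec:growth-lemma} we use only that $\ph$ is $\alpha$-H\"older and that the gap in \eqref{eqn:gap} is at least $\Gamma$. Those results therefore hold, with the same parameters, for $\ph+sq$ when $q$ is $\alpha$-H\"older and $s$ is small. Constants $C$ are independent of $n$ and of the curves, while $C_n$ may depend on $n$.

\subsection{Nodes and weights}

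Choose once and for all a set $S(\sigma)$ as in Lemma \ref{lem:subdivide} for each $\sigma\in\CCC$. A \emph{node} of generation $n$ for $\sigma$ is a composition $\theta=\theta_0\cdots\theta_{n-1}$, where
\[
\sigma_0=\sigma,\qquad\theta_k\in S(\sigma_k),\qquad\sigma_{k+1}=g\sigma_k\theta_k .
\]
Write $\NNN_n(\sigma)$ for the set of these nodes, and $\sigma_\theta=g^n\sigma\theta\in\CCC$. The intervals $\theta([-1,1])$ tile the core, and $\theta([-3,3])\subset[-2,2]$ when $n\geq1$. Put
\[
w(\theta)=\max_{t\in[-3,3]}e^{S_{nL}\ph(\sigma\theta(t))},
\qquad
Z_n(\sigma)=\sum_{\theta\in\NNN_n(\sigma)}w(\theta).
\]
The weights are submultiplicative under concatenation of nodes. The curve $g^k\sigma\theta$ has speed at most $6^{k-n}\rho$, which gives bounded distortion:
\begin{equation}\label{eqn:distortion}
\text{$S_{nL}\ph\circ\sigma\theta$ has $\alpha$-H\"older constant at most $C$.}
\end{equation}
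Since $\frac1n\max S_n\ph\to\sup_\nu\int\ph\,d\nu$, we also have
\begin{equation}\label{eqn:w-small}
w(\theta)\leq e^{nL(P-\Gamma)+o(n)}.
\end{equation}

Call $\theta\in\NNN_n(\sigma)$ \emph{critical} if $|\sigma'|<\rho A^{-n}$ somewhere on $\theta([-3,3])$. In that case each $\theta_k$ is one of the maps counted in (d). So there are at most $B^n$ critical nodes, and
\begin{equation}\label{eqn:critical}
\sum_{\theta\text{ critical}}w(\theta)\leq e^{nL(P-\Gamma+\eta)+o(n)}.
\end{equation}

\subsection{Stationary branches}\label{sec:branches}

Let $\Omega$ be the compact space of sequences $(\sigma_k,S_k,\theta_k,t_k,v_k)_{k\in\mathbb Z}$ of the following form. The pair $(\sigma_k,S_k)$ satisfies (a)--(d), $\theta_k\in S_k$, $t_k\in[-3,3]$, and $v_k$ is a tangent line at $x_k:=\sigma_k(t_k)$ that contains $\sigma_k'(t_k)$. Moreover,
\[
\sigma_{k+1}=g\sigma_k\theta_k,\qquad t_k=\theta_k(t_{k+1}),\qquad v_{k+1}=Dg(v_k).
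\]
It follows that $x_{k+1}=g(x_k)$ and
\begin{equation}\label{eqn:derivative}
\sigma_{k+1}'(t_{k+1})=\theta_k'\,Dg\big(\sigma_k'(t_k)\big).
\end{equation}

A \emph{marking} of a node $\theta\in\NNN_n(\sigma)$ is a point $t_0\in\theta([-3,3])$ together with a tangent line containing $\sigma'(t_0)$. It determines the coordinates $0\leq k<n$ of such a sequence.

Suppose that for infinitely many $n$ we have a curve $\sigma^n\in\CCC$, a marking of each node in $\NNN_n(\sigma^n)$, and a probability vector $\PP_n$ on these nodes. Fill in the other coordinates arbitrarily, so that $\PP_n$ becomes a measure on the ambient product space, and average it over the first $n$ shifts. Any weak limit $\PP$ of these averages is a shift-invariant probability measure on $\Omega$. We call it a \emph{limit measure}.

Let $\FFF$ be the $\sigma$-algebra generated by $(\sigma_k,S_k)_{k\leq0}$ and $(\theta_k)_{k<0}$. The amount of branching is measured by the conditional entropy $H(\PP):=H_\PP(\theta_0\mid\FFF)$.

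\begin{lemma}\label{lem:entropy}
Let $\PP$ be a shift-invariant probability measure on $\Omega$, and let $\nu$ be the law of $x_0$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $\PP$ is the limit measure of $(\PP_n)$ along a subsequence, then $H(\PP)\geq\varlimsup\frac1nH(\PP_n)$ along that subsequence, where $H(\PP_n)$ is Shannon entropy.
\item $H(\PP)$ is the average of $H$ over the ergodic components of $\PP$.
\item $H(\PP)\leq h(g,\nu)+L\eta$.
\item If $\sigma_0'(t_0)=0$ almost surely, then $H(\PP)\leq\log B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we follow Misiurewicz \cite{Mi76}. Let $\xi$ be a finite $\FFF$-measurable partition with $\PP$-null boundaries that depends only on the coordinates $-j,\dots,0$. Under $\PP_n$, for $j\leq k<n$, the element of $\xi$ containing the $k$th shift is determined by $\theta_0,\dots,\theta_{k-1}$. Conditional entropy is concave in the measure, so
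\[
H(\PP_n)=\sum_{k<n}H_{\PP_n}(\theta_k\mid\theta_0,\dots,\theta_{k-1})\leq nH_{\bar\PP_n}(\theta_0\mid\xi)+O(1),
\]
where $\bar\PP_n$ is the averaged measure. Let $n\to\infty$, and then let $\xi$ increase to $\FFF$.

The quantity $H(\PP)$ depends only on the factor $(\sigma_k,S_k,\theta_k)_k$, whose invariant sets are $\FFF$-measurable mod $0$. This gives (ii).

For (iii), partition $\RR^d$ into cubes of side $\rho$. Let $U_k$ and $V_k$ be the cubes containing $\sigma_k(0)$ and $x_k$. Given $V_k$, there are at most $7^d$ possibilities for $U_k$. So the process $(U_k)$ has entropy at most $h(g,\nu)+d\log7$. By (c),
\[
H(\theta_0\mid\FFF)\leq H(U_1\mid\FFF)+H(\theta_0\mid\FFF\vee U_1)\leq H(U_1\mid U_0,U_{-1},\dots)+\log B .
\]

In (iv), $(g\sigma_0)'$ vanishes at $t_0\in\theta_0([-3,3])$. By (d), $\theta_0$ takes at most $B$ values given $\FFF$.
\end{proof}

\section{Contraction on average}\label{sec:contraction}

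For $\theta\in\NNN_n(\sigma)$, let $a(\theta)=A^n$ if $\theta$ is critical. Otherwise let
\[
a(\theta)=\max_{t\in\theta([-3,3])}\frac{|\det Dg^n_{\sigma(t)}|\;|\sigma'(t)|}{|(g^n\sigma)'(t)|},
\]
which is the largest factor by which $g^n$ stretches the direction normal to the curve. In both cases $A^{-n}\leq a(\theta)\leq A^n$.

\begin{proposition}\label{prop:key}
We have
\begin{gather}
\varlimsup_{n\to\infty}\frac1{nL}\log\sup_{\sigma\in\CCC}Z_n(\sigma)\leq P+\eta,\label{eqn:crude}\\
\varlimsup_{n\to\infty}\frac1{nL}\log\sup_{\sigma\in\CCC}\sum_{\theta\in\NNN_n(\sigma)}w(\theta)\big((\theta')^\beta+a(\theta)^\beta\big)\leq P-\frac{\beta\Gamma}4.\label{eqn:key}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{eqn:critical}, the terms $w(\theta)a(\theta)^\beta$ with $\theta$ critical contribute a rate of at most $P-\Gamma+\eta+\beta R\leq P-\beta\Gamma/4$. So we may discard them. Mark each non-critical node at a point where the maximum defining $a(\theta)$ is attained, and mark the critical nodes arbitrarily. The quantities $\log\theta'$ and, for non-critical nodes, $\log a(\theta)$ are then Birkhoff sums of the continuous functions
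\[
\Psi_1=\log\theta_0',\qquad\Psi_2=\log|\det Dg_{x_0}|-\log\|Dg|_{v_0}\| .
\]
Both are at most $LR$. Put $\Psi_0=0$.

For each of the three sums, choose curves that realize its upper growth rate, and take $\PP_n$ proportional to the summands. The logarithm of the sum equals $H(\PP_n)$ plus the expected logarithm of a summand. By \eqref{eqn:distortion} and Lemma \ref{lem:entropy}(i),(ii), the growth rate is at most the supremum over ergodic $\PP$ of
\begin{equation}\label{eqn:free-energy}
\frac1LH(\PP)+\int\ph\,d\bar\nu+\frac\beta L\int\Psi_i\,d\PP .
\end{equation}
Here $\bar\nu=\frac1L\sum_{j<L}f^j_*\nu$, which is $f$-ergodic and has $h(f,\bar\nu)=h(g,\nu)/L$. For $i=0$, Lemma \ref{lem:entropy}(iii) gives \eqref{eqn:crude}. Now let $i\in\{1,2\}$. By \eqref{eqn:derivative}, the event $\sigma_0'(t_0)=0$ is invariant, so there are two cases.

\emph{Case 1: $\sigma_0'(t_0)=0$ almost surely, or $h(f,\bar\nu)\leq\Gamma/2$.} Then $H(\PP)/L\leq\Gamma/2+\eta$ by Lemma \ref{lem:entropy}(iii),(iv). So \eqref{eqn:free-energy} is at most
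\[
\Gamma/2+\eta+(P-\Gamma)+\beta R\leq P-\Gamma/4+\eta\leq P-\beta\Gamma/4 .
\]

\emph{Case 2: $\sigma_0'(t_0)\neq0$ almost surely, and $h(f,\bar\nu)>\Gamma/2$.} By \eqref{eqn:derivative}, the bounded function $\log\theta_0'+\log\|Dg|_{v_0}\|$ is a measurable coboundary, so its integral is zero. Therefore
\[
\int\log\|Dg|_{v_0}\|\,d\PP=-\int\log\theta_0'\,d\PP>0 .
\]
The left side is the Lyapunov exponent of $v_0$ under $g$. It is positive, so by \ref{F:ruelle} it equals $L\chi^+(\bar\nu)$. Hence $\int\Psi_1\,d\PP=-L\chi^+(\bar\nu)$ and $\int\Psi_2\,d\PP=L\chi^-(\bar\nu)$. Both are at most $-L\Gamma/2$, again by \ref{F:ruelle}. By Lemma \ref{lem:entropy}(iii), \eqref{eqn:free-energy} is at most $P+\eta-\beta\Gamma/2\leq P-\beta\Gamma/4$.
\end{proof}

The next lemma takes the place of stable holonomy. It concerns a fixed iterate and curves that are very close, so linearization suffices.

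\begin{lemma}\label{lem:match}
For each $n\geq1$ there is $\eps_n>0$ with the following property. Let $\sigma,\tau\in\CCC$ and $\eps:=\|\sigma-\tau\|_\infty\leq\eps_n$. Then there is $u\colon[-2,2]\to(-3,3)$, with Lipschitz $(r-1)$st derivative, such that $|u(t)-t|\leq C_n\eps$ and $|u'-1|\leq\frac12$, and such that for every $\theta\in\NNN_n(\sigma)$,
\[
\tau_\theta:=g^n\tau u\theta\in\CCC
\qquad\text{and}\qquad
\|\tau_\theta-\sigma_\theta\|_\infty\leq2a(\theta)\eps .
\]
\end{lemma}

\begin{proof}
Below, $o(\cdot)$ refers to $\eps\to0$ with $n$ fixed, and is uniform in $\sigma$ and $\tau$. Put $T=g^n$, $\Delta=\tau-\sigma$, $X=(T\sigma)'$, and $Y=DT_\sigma\Delta$. Since $\|\Delta\|_r\leq2\rho$, interpolation shows that $\Delta=o(1)$ in $C^{r-1}$.

Let $\zeta(t)\in[0,1]$ be a fixed Lipschitz function of $|\sigma'(t)|$ that equals $1$ where $|\sigma'|\geq\rho A^{-n}$ and $0$ where $|\sigma'|\leq\rho A^{-n}/2$. The vector-valued function
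\[
\xi_0=-\zeta\,\frac{(DT_\sigma)^*X}{|X|^2}
\]
has Lipschitz norm at most $C_n$, and $|\xi_0||X|\leq A^n$. Mollify it at a scale depending only on $n$. This gives $\xi$ on $[-2,2]$ with $C^r$ norm at most $C_n$ and $|\xi-\xi_0||X|\leq A^{-n}/2$. Define
\[
u(t)=t+\langle\xi(t),\Delta(t)\rangle .
\]
Then $|u(t)-t|\leq C_n\eps$, the map $u$ tends to the identity in $C^{r-1}$, and $u^{(r)}=\langle\xi,\Delta^{(r)}\rangle+o(1)$ almost everywhere.

Taylor expansion gives
\[
T\tau u-T\sigma=\Big(Y-\zeta\frac{\langle Y,X\rangle}{|X|^2}X\Big)+\langle\xi-\xi_0,\Delta\rangle X+o(\eps).
\]
The first term always has norm at most $|Y|\leq A^n\eps$. Where $\zeta=1$, it is the component of $Y$ normal to $X$, and has norm $|Y\wedge X|/|X|\leq\eps|\det DT|\,|\sigma'|/|X|$. So on $\theta([-3,3])$ it is at most $a(\theta)\eps$. Since $a(\theta)\geq A^{-n}$, the distance estimate follows for small $\eps$.

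It remains to check that $\tau_\theta\in\CCC$. The derivatives of $T\tau u-T\sigma$ of order less than $r$ are $o(1)$. At order $r$, the chain rule gives, almost everywhere,
\[
(T\tau u-T\sigma)^{(r)}=DT_\sigma\big(\tau^{(r)}\circ u-\sigma^{(r)}\big)+u^{(r)}X+o(1).
\]
This has norm at most $2A^n\rho+2(A^n+1)\rho+o(1)\leq7A^n\rho$. By (a) we have $(\theta')^r\leq(216A)^{-n}$, so $\|\tau_\theta-\sigma_\theta\|_r\leq\rho/2$. By (b) we have $\|\sigma_\theta\|_r\leq\rho/2$.
\end{proof}

\section{Quasi-compactness; proof of Theorem \ref{thm:spectral}}\label{sec:spectral}

Subtracting a constant from $\ph$, we assume from now on that
\[
P=0 .
\]

\subsection{The norms}

Write $|\psi|_b$ for the sum of the supremum norm and the $b$-H\"older constant of $\psi$. Let $\TTT_b$ be the set of $\psi$ supported in $[-2,2]$ with $|\psi|_b\leq1$. With $\sigma$ and $\tau$ ranging over $\CCC$, define
\begin{equation}\label{eqn:norms}
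\begin{gathered}
|G|_w=\sup_{\sigma,\ \psi\in\TTT_{3\beta}}|G_\sigma(\psi)|,
\qquad
\|G\|_s=\sup_{\sigma,\ \psi\in\TTT_\beta}|G_\sigma(\psi)|,\\
\|G\|_u=\sup_{\sigma\neq\tau,\ \psi\in\TTT_{3\beta}}\frac{|G_\sigma(\psi)-G_\tau(\psi)|}{\|\sigma-\tau\|_\infty^\beta},
\qquad
\|G\|=\|G\|_s+\|G\|_u .
\end{gathered}
\end{equation}
These are finite on $\BBB_0$, because $\|\sigma'-\tau'\|_\infty\leq C\|\sigma-\tau\|_\infty^{1/2}$ and $\beta\leq\alpha/2$. Let $\BBB$ be the completion of $\BBB_0$ in $\|\cdot\|$. The norm is a supremum of linear functionals, so an element of $\BBB$ is determined by the numbers $G_\sigma(\psi)$. Since $\CCC$ is compact and $\TTT_{3\beta}$ is compact for $|\cdot|_\beta$, the Arzel\`a--Ascoli theorem shows that the unit ball of $\BBB$ is totally bounded for $|\cdot|_w$.

Let $\gamma$ be a curve on an open interval with Lipschitz $(r-1)$st derivative, and let $\psi$ be $\beta$-H\"older with compact support. By a partition of unity and affine changes of variable, $G\mapsto G_\gamma(\psi)$ is bounded on $\BBB_0$, so it extends to $\BBB$. The following properties pass to the completion. The quantity $G_\gamma(\psi)$ is invariant under changes of parameter of the same smoothness. It is continuous in $\gamma$ under uniform convergence with bounded $\|\gamma\|_r$.

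We will use the interpolation inequality
\begin{equation}\label{eqn:interpolate}
|\psi|_{3\beta}\leq K\ \text{ and }\ \|\psi\|_\infty\leq K\eps^{3\beta}
\quad\Longrightarrow\quad
|\psi|_\beta\leq CK\eps^{2\beta}.
\end{equation}
On $\BBB_0$ we have
\begin{equation}\label{eqn:scaling}
(\LLL^nG)_\gamma(\psi)=G_{f^n\gamma}\big(\psi\,e^{S_n\ph\circ\gamma}\big).
\end{equation}
Cut the domain into a fixed number of pieces on which $f\sigma$ rescales to an element of $\CCC$, and use \eqref{eqn:interpolate} to compare the weights on two curves. This shows that $\LLL$ is bounded for $|\cdot|_w$, $\|\cdot\|_s$, and $\|\cdot\|$. So $\LLL$ extends to $\BBB$, and \eqref{eqn:scaling} holds there. In the same way, multiplication by an $\alpha$-H\"older function on $M$ is bounded on $\BBB$.

\subsection{The Lasota--Yorke inequality}

Every test function is a sum of a bounded number of test functions, each supported in the core of a curve $\sigma\kappa\in\CCC$ with $\kappa$ affine. So at the cost of a constant factor, it suffices to treat $\psi$ supported in the core.

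Fix $\sigma$ and $n$. Let $b$ equal $1$ on $[-1,1]$, vanish outside $[-2,2]$, and be affine in between. List $\NNN_n(\sigma)$ as $\theta^1,\theta^2,\dots$ in order of decreasing slope, and put
\[
\zeta_{\theta^i}=\max_{j\leq i}b\circ(\theta^j)^{-1}-\max_{j<i}b\circ(\theta^j)^{-1},
\]
where the empty maximum is $0$. Then $\sum_\theta\zeta_\theta=1$ on the core. Each $\zeta_\theta\circ\theta$ takes values in $[0,1]$, is supported in $[-2,2]$, and is $2$-Lipschitz. By \eqref{eqn:distortion}, the function $\psi_\theta=(\zeta_\theta e^{S_{nL}\ph\circ\sigma})\circ\theta$ has $|\psi_\theta|_{3\beta}\leq Cw(\theta)$. Moreover,
\begin{equation}\label{eqn:decompose}
(\LLL^{nL}G)_\sigma(\psi)=\sum_{\theta\in\NNN_n(\sigma)}G_{\sigma_\theta}\big(\psi_\theta\cdot\psi\circ\theta\big).
\end{equation}
In particular, for $\psi$ supported in the core,
\begin{equation}\label{eqn:by-Z}
|(\LLL^{nL}G)_\sigma(\psi)|\leq C\,|\psi|_\beta\,\|G\|_s\,Z_n(\sigma).
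\end{equation}

Let $K_n$ denote the supremum in \eqref{eqn:key}, so that $K_n\to0$. If $|\psi|_\beta\leq1$, then $\psi\circ\theta-\psi(\theta(0))$ has $\beta$-H\"older norm at most $C(\theta')^\beta$ on $[-2,2]$. Splitting $\psi\circ\theta$ accordingly in \eqref{eqn:decompose} gives
\begin{equation}\label{eqn:LYs}
\|\LLL^{nL}G\|_s\leq CK_n\|G\|_s+C_n|G|_w .
\end{equation}

Now let $|\psi|_{3\beta}\leq1$ and $\eps=\|\sigma-\tau\|_\infty\leq\eps_n$, and take $u$ from Lemma \ref{lem:match}. By \eqref{eqn:interpolate}, replacing $\psi$ by $\psi\circ u^{-1}$ changes $(\LLL^{nL}G)_\tau(\psi)$ by at most $C_n\eps^{2\beta}\|G\|_s$. A change of variable gives
\[
(\LLL^{nL}G)_\tau(\psi\circ u^{-1})=\sum_{\theta\in\NNN_n(\sigma)}G_{\tau_\theta}\Big(\big(\psi\,\zeta_\theta\,e^{S_{nL}\ph\circ\tau u}\big)\circ\theta\Big).
\]
Replacing $\tau u$ by $\sigma$ in the exponent costs another $C_n\eps^{2\beta}\|G\|_s$. The test functions are now those of \eqref{eqn:decompose}, so Lemma \ref{lem:match} yields
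\[
|(\LLL^{nL}G)_\sigma(\psi)-(\LLL^{nL}G)_\tau(\psi)|\leq CK_n\eps^\beta\|G\|_u+C_n\eps^{2\beta}\|G\|_s .
\]
Given $\eps_*\leq\eps_n$, use this for pairs of curves at distance at most $\eps_*$, and use the weak norm for the other pairs. We get
\begin{equation}\label{eqn:LYu}
\|\LLL^{nL}G\|_u\leq CK_n\|G\|_u+C_n\eps_*^\beta\|G\|_s+C_n\eps_*^{-\beta}|G|_w .
\end{equation}
Choose $n$ large and then $\eps_*$ small. Then \eqref{eqn:LYs} and \eqref{eqn:LYu} give
\[
\|\LLL^{nL}G\|\leq\tfrac12\|G\|+C_n|G|_w .
\]
This inequality can be iterated, because $\LLL$ is bounded for $|\cdot|_w$. By Hennion's theorem \cite{He93}, the essential spectral radius of $\LLL$ is at most $2^{-1/nL}<1$.

\subsection{The spectral radius}

Suppose that $\LLL G=\lambda G$ with $G\neq0$ and $|\lambda|>1$. By continuity, $G_\gamma(\psi)\neq0$ for some $\psi$ and some $C^\infty$ curve $\gamma$. Build a second tree with parameters $r'\geq r$, $L'$, $\rho'\leq\rho$, and $\eta'\leq2R/r'$. Its class of curves $\CCC'$ is contained in $\CCC$, so \eqref{eqn:by-Z} holds for this tree too. Cut $\gamma$ into finitely many curves of $\CCC'$. Then \eqref{eqn:crude} gives $|\lambda|\leq e^{\eta'}$, which is false for large $r'$. So the spectral radius is at most $1$.

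Conversely, let $\eps>0$. By \ref{F:katok} and \eqref{eqn:gap}, there is a horseshoe on which $\ph$ has pressure greater than $-\eps$. Let $\gamma$ be a local unstable manifold of a point in it. A Markov partition and bounded distortion give $\Lambda_n(\gamma)\geq ce^{-\eps n}$ with $c>0$. Hence
\begin{equation}\label{eqn:lower}
\|\LLL^n\one\|^{1/n}\to1 .
\end{equation}
This proves Theorem \ref{thm:spectral}. \qed

\medskip
It follows that there are $\delta>0$ and an integer $J$ such that, in operator norm,
\begin{equation}\label{eqn:peripheral}
\LLL^n=\sum_\omega\omega^n\Pi_\omega(n)+O(e^{-\delta n}).
\end{equation}
The sum is over the finitely many eigenvalues of modulus $1$, and each $\Pi_\omega$ is a polynomial of degree at most $J$ with coefficients of finite rank.

\section{Uniform counting bounds and the peripheral spectrum}\label{sec:peripheral}

Write $G\geq0$ if $G_\sigma(\psi)\geq0$ for all $\sigma\in\CCC$ and all test functions $\psi\geq0$. In this case $G_\gamma$ is a Radon measure on the interior of the domain of each curve $\gamma$. By \eqref{eqn:distortion} and \eqref{eqn:scaling}, for $\theta\in\NNN_n(\sigma)$ and Borel $E\subset[-1,1]$,
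\begin{equation}\label{eqn:mass}
C^{-1}w(\theta)\,G_{\sigma_\theta}(E)\leq(\LLL^{nL}G)_\sigma(\theta E)\leq w(\theta)\,G_{\sigma_\theta}(E)\leq Cw(\theta)\|G\| .
\end{equation}

\subsection{Polynomial bounds}\label{sec:growth-lemma}

\begin{lemma}\label{lem:polynomial}
We have $\sup_{\sigma\in\CCC}Z_n(\sigma)\leq Cn^J$ for $n\geq1$.
\end{lemma}

\begin{proof}
By \eqref{eqn:critical}, there is $K$ such that the critical nodes of generation $K$ have total weight at most $\frac12$. If the length of $\sigma$ over the core is small enough, then $|\sigma'|<\rho A^{-K}$ on the core, and every node of generation $K$ is critical. Hence $Z_K(\sigma)\leq\frac12+C\one_\sigma((-1,1))$ for all $\sigma\in\CCC$. Submultiplicativity and \eqref{eqn:mass} give
\[
Z_{n+K}(\sigma)\leq\tfrac12Z_n(\sigma)+C(\LLL^{nL}\one)_\sigma((-1,1)).
\]
The last term is $O(n^J)$ by \eqref{eqn:peripheral}.
\end{proof}

\begin{lemma}\label{lem:positive}
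There is a nonzero $F\geq0$ with $\LLL F=F$. For any such $F$, the measures $F_\sigma$ are non-atomic and give no weight to $\{\sigma'=0\}$.
\end{lemma}

\begin{proof}
By \eqref{eqn:lower}, the polynomials $\Pi_\omega(n)\one$ are not all zero. Let $j$ be their largest degree, and let $F_\omega$ be the coefficient of $n^j$ in $\Pi_\omega(n)\one$, so that $\LLL F_\omega=\omega F_\omega$. The sequence $\sum_\omega\omega^nF_\omega$ is almost periodic and asymptotic to $n^{-j}\LLL^n\one\geq0$, so its terms are nonnegative. Its mean $F:=F_1$ is therefore nonnegative, and $|(F_\omega)_\sigma(\psi)|\leq F_\sigma(\psi)$ for $\psi\geq0$. Thus $F\neq0$. The last claim follows from \eqref{eqn:mass}, together with \eqref{eqn:w-small} and \eqref{eqn:critical}.
\end{proof}

\subsection{Typical branches}

For the rest of this section, assume that there is a unique equilibrium measure $\mu$. It is ergodic and has positive entropy.

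\begin{lemma}\label{lem:typical}
Suppose that $\PP_n(\theta)\leq Cw(\theta)$ for all $n$ and $\theta$, and that each node is marked at $\theta(0)$. Then every limit measure $\PP$ has the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item The law $\nu$ of $x_0$ satisfies $\frac1L\sum_{j<L}f^j_*\nu=\mu$.
\item Almost surely, the image of $\sigma_0$ lies in a compact arc of $\Wu(x_0)$.
\item With positive probability, $|t_0|<1$ and $\sigma_0'(t_0)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be $\alpha$-H\"older and let $s>0$ be small. Lemma \ref{lem:polynomial}, applied to $\ph+sq$ minus its pressure, gives
\[
\int e^{sS_{nL}q(x_0)}\,d\PP_n\leq e^{nLP(\ph+sq)+o(n)}.
\]
Let $\bar\nu$ be the average in (i). Jensen's inequality gives $s\int q\,d\bar\nu\leq P(\ph+sq)$. Letting $s\to0$ and using \ref{F:usc}, we get $\int q\,d\bar\nu\leq\int q\,d\mu$. Since $q$ is arbitrary, (i) follows.

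The curve $g^{-k}\sigma_0=\sigma_{-k}\theta_{-k}\cdots\theta_{-1}$ passes through $x_{-k}$ and has diameter at most $6^{1-k}\rho$. By (i) we have $\nu\leq L\mu$, so \ref{F:pesin} applies $\nu$-almost everywhere. By recurrence, $b(x_{-k})$ is bounded below along a subsequence. For large $k$ in that subsequence, $g^{-k}\sigma_0$ lies in a compact arc of $\Wu(x_{-k})$. This gives (ii).

By \eqref{eqn:w-small} and Lemma \ref{lem:entropy}(i), we have $H(\PP)\geq L\Gamma>\log(B+2)$. Almost surely, $t_k$ lies in the core for all $k$. If $|t_0|=1$, then $\theta_0$ corresponds to one of the two outermost tiles. If $\sigma_0'(t_0)=0$, then $\theta_0$ is one of the maps counted in (d). So if (iii) failed we would have $H(\PP)\leq\log(B+2)$.
\end{proof}

We say that $G\geq0$ \emph{charges} a compact embedded arc if $G_\gamma$ is nonzero on the interior of a regular parametrization $\gamma$ of the arc. It charges $\Wu(x)$ if it charges some compact arc of $\Wu(x)$.

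\begin{lemma}\label{lem:charges}
If $F\geq0$ is nonzero and $\LLL F=F$, then $F$ charges $\Wu(x)$ for $\mu$-a.e.\ $x$.
\end{lemma}

\begin{proof}
Let $\ZZZ$ be the set of $\tau\in\CCC$ such that $F_\tau=0$ on $(-3,3)$. It is closed and contains the constant curves. Put $E(\sigma)=\dist(\sigma,\ZZZ)^\beta$, using the uniform metric. Since $\|F\|_u<\infty$, we have $F_\sigma([-1,1])\leq CE(\sigma)$.

Fix $n$ with $2^\beta K_n\leq\frac12$. Call $\sigma$ \emph{far} if $\dist(\sigma,\ZZZ)>\eps_n$. If $\sigma$ is not far, apply Lemma \ref{lem:match} with a nearest $\tau\in\ZZZ$. The curves $\tau_\theta$ lie in $\ZZZ$ by \eqref{eqn:scaling}, so
\[
\sum_{\theta\in\NNN_n(\sigma)}w(\theta)E(\sigma_\theta)\leq\tfrac12E(\sigma).
\]
If $\sigma$ is far, the same sum is at most $C_*E(\sigma)$ for some constant $C_*\geq1$. For $\theta\in\NNN_{jn}(\sigma)$, let $N(\theta)$ count the far curves among $\sigma_0,\sigma_n,\dots,\sigma_{(j-1)n}$. By induction on $j$,
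\begin{equation}\label{eqn:far}
\sum_{\theta\in\NNN_{jn}(\sigma)}w(\theta)E(\sigma_\theta)(2C_*)^{-N(\theta)}\leq2^{-j}E(\sigma).
\end{equation}

Choose $\sigma$ with $F_\sigma([-1,1])>0$, and let $\PP_{jn}(\theta)$ be proportional to $F_\sigma(\theta([-1,1]))$. By \eqref{eqn:mass}, we have $\PP_{jn}(\theta)\leq Cw(\theta)E(\sigma_\theta)\leq Cw(\theta)$. By \eqref{eqn:far},
\[
\PP_{jn}(N\leq cj)\leq C2^{-j}(2C_*)^{cj},
\]
which tends to $0$ if $c>0$ is small. So a limit measure gives positive weight to the closed set $\{\dist(\sigma_0,\ZZZ)\geq\eps_n\}$.

On this set $F_{\sigma_0}\neq0$. By Lemma \ref{lem:positive}, $F_{\sigma_0}$ is nonzero on some interval where $\sigma_0'\neq0$. By Lemma \ref{lem:typical}(i),(ii), $F$ charges $\Wu(x)$ for a set of $x$ of positive $\mu$-measure. This set is invariant by \eqref{eqn:scaling}, and $\mu$ is ergodic.
\end{proof}

\subsection{Uniform bounds}

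Call a number $\omega$ of modulus $1$ \emph{non-resonant} if no power $\omega^k\neq1$, $k\in\mathbb Z$, is an eigenvalue of $(f,\mu)$. In particular, $1$ is non-resonant.

Fix a non-resonant $\omega$. Let $Y$ be the closed subgroup of the circle that it generates, with Haar measure $dz$, and let $\hat f(x,z)=(fx,\omega^{-1}z)$. Then $\mu\times dz$ is the only $\hat f$-invariant measure that projects to $\mu$. Indeed, for such a measure, the conditional expectation given $x$ of a nontrivial character of $Y$ is an eigenfunction of $(f,\mu)$ whose eigenvalue is a nontrivial power of $\omega$, so it vanishes. Since $\mu$ is ergodic, it follows that $\mu\times dz$ is ergodic.

\begin{proposition}\label{prop:uniform}
Let $(F^z)_{z\in Y}$ be a continuous family of nonzero elements of $\BBB$ with $F^z\geq0$ and $\LLL F^z=F^{\omega z}$. Then the following hold.
\begin{enumerate}[label=\upshape(\roman*)]
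\item For almost every $(x,z)$, $F^z$ charges every arc around $x$ in $\Wu(x)$.
\item $\sup_{n,\sigma}Z_n(\sigma)<\infty$, and $\varlimsup_nZ_n(\sigma)\leq CF^1_\sigma((-1,1))$ for all $\sigma\in\CCC$.
\item For every eigenvector $G$ of $\LLL$ with eigenvalue of modulus $1$, there is $C$ such that $|G_\sigma(\psi)|\leq CF^1_\sigma(\psi)$ for all $\sigma\in\CCC$ and $\psi\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:charges} to $\int F^z\,dz$. By Fubini's theorem and Egorov's theorem, there is a set of pairs $(x,z)$ of positive measure, with a compact arc $I(x)\subset\Wu(x)$ around $x$, on which $F^z$ charges $I(x)$ and $|f^{-n}I(x)|\to0$ uniformly. By ergodicity, almost every $(x,z)$ visits this set infinitely often under $\hat f$. At such times $n$, \eqref{eqn:scaling} shows that $F^z$ charges $f^{-n}I(f^nx)$. These arcs shrink to $x$, which proves (i).

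For (ii), we claim that there are $K$ and $c>0$ such that for all $\sigma\in\CCC$ and $z\in Y$,
\begin{equation}\label{eqn:dichotomy}
F^z_\sigma((-1,1))\leq c\quad\Longrightarrow\quad Z_K(\sigma)\leq\tfrac12 .
\end{equation}
Suppose not. Then for each $K$ there are $\sigma$ and $z$ with $Z_K(\sigma)>\frac12$ and $F^z_\sigma((-1,1))\leq e^{-KL\|\ph\|_\infty}/K$. Put $\PP_K(\theta)=w(\theta)/Z_K(\sigma)\leq2w(\theta)$. Adjoin the coordinate $z_k=\omega^{-kL}z$ to the branches, and take a limit measure.

Along every branch, \eqref{eqn:scaling} gives $F^{z_k}_{\sigma_k}((-1,1))\leq1/K$ for $k\leq K$. This quantity is lower semi-continuous in $(\sigma_k,z_k)$, so in the limit $F^{z_0}_{\sigma_0}((-1,1))=0$ almost surely. By Lemma \ref{lem:typical}(ii),(iii), with positive probability $F^{z_0}$ fails to charge some arc around $x_0$ in $\Wu(x_0)$.

On the other hand, the law of $(x_0,z_0)$ is $\hat f^L$-invariant. Its average over $L$ iterates of $\hat f$ projects to $\mu$ by Lemma \ref{lem:typical}(i), so that average is $\mu\times dz$. The law is therefore absolutely continuous with respect to $\mu\times dz$. This contradicts (i) and proves the claim.

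By \eqref{eqn:dichotomy}, we have $Z_K(\sigma)\leq\frac12+CF^z_\sigma((-1,1))$ for all $\sigma$ and $z$. Apply this to each $\sigma_\theta$ with $\theta\in\NNN_n(\sigma)$ and $z=\omega^{-nL}$. Then \eqref{eqn:mass} gives
\[
Z_{n+K}(\sigma)\leq\tfrac12Z_n(\sigma)+CF^1_\sigma((-1,1)),
\]
and (ii) follows.

For (iii), the bound \eqref{eqn:by-Z} and (ii) give $|G_\sigma(\psi)|\leq C|\psi|_\beta F^1_\sigma((-1,1))$ whenever $\psi$ is supported in the core. Now let $\psi\geq0$ be any test function. Split it using piecewise linear hat functions supported on intervals $I_i$ of length $2s$, with each point in the interior of at most two of them. Rescale $I_i$ to the core. The $i$th piece then has $\beta$-H\"older norm at most $C(\min_{I_i}\psi+o(1))$ as $s\to0$. Summing over $i$ and letting $s\to0$ gives (iii).
\end{proof}

\begin{proposition}\label{prop:simple}
If the equilibrium measure $\mu$ is unique, then $J=0$ in \eqref{eqn:peripheral}, the eigenvalue $1$ is simple, and every eigenvalue of modulus $1$ is a root of unity. If $\mu$ is also mixing, then $1$ is the only such eigenvalue.
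\end{proposition}

\begin{proof}
Let $F$ be as in Lemma \ref{lem:positive}, and apply Proposition \ref{prop:uniform} with $\omega=1$ and $F^1=F$. By part (ii) and \eqref{eqn:by-Z}, the sequence $(\LLL^{nL}G)_\sigma(\psi)$ is bounded for all $G$, $\sigma$, and $\psi$. So there are no Jordan blocks for eigenvalues of modulus $1$, and we can take $J=0$.

Let $\LLL G=\omega G$ with $G\neq0$ and $\omega$ non-resonant. Multiplying $G$ by a scalar, we may assume that $\re G_\sigma(\psi)>0$ for some $\sigma$ and some $\psi\geq0$. Let $t\geq0$ be the largest number such that $F-t\re G\geq0$, and put $F^z=F-t\re(zG)$ for $z\in Y$. Then $\LLL F^z=F^{\omega z}$. The forward orbit of $1$ is dense in $Y$, so every $F^z$ is nonnegative, and if one of them is zero then all are.

If $F^1\neq0$, then Proposition \ref{prop:uniform}(iii) gives $\re G\leq CF^1$, which contradicts the maximality of $t$. So $F=t\re G$. This is impossible if $\omega\neq1$, since $\re G$ lies in the sum of the eigenspaces of $\omega$ and $\bar\omega$. For $\omega=1$, it shows that every real eigenvector is a multiple of $F$.

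Thus $1$ is simple and is the only non-resonant eigenvalue of $\LLL$. By \ref{F:unique}, the eigenvalues of $(f,\mu)$ are roots of unity, so any $\omega$ that is not a root of unity is non-resonant. If $\mu$ is mixing, then every $\omega$ is non-resonant.
\end{proof}

\section{Weights for leaf measures; proof of Theorems \ref{thm:growth} and \ref{thm:leaf}}

A smooth curve on $[0,1]$ extends slightly past its endpoints and splits into finitely many cores of curves in $\CCC$. The number of pieces is controlled by its $C^r$ norm. So it suffices to consider the core of a single $\sigma\in\CCC$.

\subsection{Asymptotics}

We must pass from H\"older test functions to the indicator function of the core. Let $c=\min_{\theta\in\Theta}\theta'$. Choose $b_k$ with values in $[0,1]$, supported in the core, with Lipschitz constant at most $c^{-k}$, and equal to $1$ on all but the two outermost tiles of generation $k$. By \eqref{eqn:mass} and \eqref{eqn:w-small}, for $G\geq0$ and $kL\leq n$,
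\begin{equation}\label{eqn:ends}
0\leq(\LLL^nG)_\sigma([-1,1])-(\LLL^nG)_\sigma(b_k)\leq Cn^Je^{-kL\Gamma/2}\|G\| .
\end{equation}

Put $y_n=(\LLL^n\one)_\sigma([-1,1])$, and let $\sum_je_jX^j=\prod_\omega(X-\omega)^{J+1}$. By \eqref{eqn:peripheral} and \eqref{eqn:ends},
\[
\Big|\sum_je_jy_{n+j}\Big|\leq Cc^{-k}e^{-\delta n}+Cn^Je^{-kL\Gamma/2}.
\]
Take $k=\lfloor\eps n\rfloor$ with $\eps>0$ small. The right side is then $O(e^{-\delta'n})$ for some $\delta'>0$. Solving this recurrence one linear factor at a time gives \eqref{eqn:expansion}, with constants that are uniform in $\sigma$.

Now suppose that $\mu$ is unique. Proposition \ref{prop:simple} gives the assertions about $J$ and the numbers $\omega$. The eigenprojection for $1$ has the form $G\mapsto\ell(G)F$, and we normalize it by $\ell(\one)=1$. It is the limit of the Ces\`aro averages of $\LLL^n$, so $\ell$ is positive and $\ell(F)=1$.

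Define $m_\gamma=F_\gamma$. By \eqref{eqn:ends}, the mean of the periodic sequence in \eqref{eqn:expansion} is $\|m_\gamma\|$. For $\mu$-a.e.\ $x$, this is positive on every arc around $x$ in $\Wu(x)$, by Proposition \ref{prop:uniform}(i). The ratio $\Lambda_{n+1}(\gamma)/\Lambda_n(\gamma)$ is bounded away from $0$ and $\infty$, so every term of the periodic sequence is then positive. This proves Theorem \ref{thm:growth}. \qed

\subsection{Equidistribution}

Suppose now that $\mu$ is unique and mixing. Then $\LLL^nG=\ell(G)F+O(e^{-\delta n}\|G\|)$. Combining this with \eqref{eqn:ends} for $k=\lfloor\eps n\rfloor$, we find for $G\geq0$, with a smaller $\delta$, that
\begin{equation}\label{eqn:converge}
(\LLL^nG)_\sigma([-1,1])=\ell(G)\,F_\sigma([-1,1])+O(e^{-\delta n}\|G\|).
\end{equation}
Taking $G=\one$ and applying this to subintervals gives Theorem \ref{thm:leaf}(1). There are no atoms by Lemma \ref{lem:positive}.

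For (2), we may assume that $q\geq0$ and, after decreasing $\alpha$, that $q$ is $\alpha$-H\"older. By \eqref{eqn:scaling},
\[
(\LLL^n(q\one))_\gamma=(q\circ f^n\gamma)\,\lambda_n^\gamma,
\qquad
(\LLL^n(qF))_\gamma=(q\circ f^n\gamma)\,m_\gamma .
\]
So \eqref{eqn:converge} gives both formulas, with limits described by the probability measures $q\mapsto\ell(q\one)$ and $q\mapsto\ell(qF)$. The first is $\nu^{\mathrm u}$.

To identify the second, choose $\sigma$ with $F_\sigma([-1,1])>0$, and let $\PP_n(\theta)$ be proportional to $F_\sigma(\theta([-1,1]))$. By \eqref{eqn:mass}, Lemma \ref{lem:typical}(i) applies. The sum $S_{nL}q\circ\sigma$ varies by a bounded amount on each tile of generation $n$. Hence the Ces\`aro averages of the normalized measures $(f^n\sigma)_*(F_\sigma|_{[-1,1]})$ converge to $\mu$, and $\ell(qF)=\int q\,d\mu$.

\subsection{Comparison with the dimension theoretic measure}

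Let $(I,n)$ be a chart for $\gamma$. After rescaling $I$ to unit length, $f^n\gamma|_I$ has bounded $C^r$ norm, and it extends to a slightly larger interval with bounded $C^r$ norm. So $F_{f^n\gamma}(I)\leq C$. By \eqref{eqn:scaling},
\[
m_\gamma(I)\leq C\exp\Big(\max_IS_n\ph\circ\gamma\Big).
\]
Summing over a cover gives $m_\gamma\leq C\HHH_\gamma$.

Conversely, every sufficiently short closed interval $I$ is the core of an affine reparametrization $\sigma\in\CCC$ of $\gamma$. Since $\rho\leq2^{-r}$, the tiles of generation $n$, paired with the time $nL$, are charts. Proposition \ref{prop:uniform}(ii) gives
\[
\HHH_\gamma(I)\leq\varlimsup_nZ_n(\sigma)\leq Cm_\gamma(I).
\]
Every relatively open subset of $[0,1]$ is a countable union of such intervals with disjoint interiors. Countable subadditivity of $\HHH_\gamma$ and outer regularity of $m_\gamma$ extend the bound to all Borel sets. This proves Theorem \ref{thm:leaf}. \qed

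\end{document}
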